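# Quantization of dynamical r-matrices for reductive pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alekseev and Meinrenken constructed a family of solutions of the classical dynamical Yang–Baxter equation for a quadratic Lie algebra $\mathfrak g$ and a quadratic subalgebra $\mathfrak k$. We show that near the origin, away from its poles, each of them is the classical limit of a dynamical twist. This follows from a general theorem: if $\mathfrak g$ is any finite-dimensional Lie algebra and $\mathfrak k$ is a subalgebra with an invariant complement, then every formal solution of the modified equation, with any invariant right-hand side, has a twist quantization. This proves a conjecture of Enriquez and Etingof for reductive pairs and answers the reductive case of a question of Calaque. We also quantize all reductive Poisson homogeneous spaces, with connected stabilizer, of coboundary Poisson–Lie groups.

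## 1. Introduction

### 1.1. Definitions

Let $\mathfrak g$ be a finite-dimensional Lie algebra over a field $\Bbbk$ of characteristic zero, and let $Z\in(\wedge^3\mathfrak g)^{\mathfrak g}$. Let $\mathfrak k\subset\mathfrak g$ be a subalgebra with basis $h_i$. The pair $(\mathfrak g,\mathfrak k)$ is *reductive* if $\mathfrak g=\mathfrak k\oplus\mathfrak m$ with $[\mathfrak k,\mathfrak m]\subset\mathfrak m$. Neither Lie algebra need itself be reductive. Exterior powers consist of antisymmetric tensors, and $\operatorname{Alt}$ is the signed sum over all permutations.

A *base ring* is a commutative $\Bbbk$-algebra $R$ with a linear map $\mathfrak k\to R$, $x\mapsto\mu_x$, and commuting derivations $\partial^i$ such that $\partial^i\mu_{h_j}=\delta^i_j$. One should think of functions on a part of $\mathfrak k^*$. The Lie algebra $\mathfrak k$ acts by $x\cdot f=\sum_j\mu_{[x,h_j]}\partial^jf$. Differential operators on $R$ are polynomials in the $\partial^i$ with coefficients in $R$. They are determined by their values on polynomials in $\mu$.

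Let $\Omega=R\otimes\wedge\mathfrak k$ be the de Rham complex, with $d=\sum h_i\wedge\partial^i$. We use the following equivariant Poincaré condition:
$$H^3(\Omega^{\mathfrak k})=0,\qquad H^1\big((\mathfrak k^*\otimes\Omega)^{\mathfrak k}\big)=0.\tag{P}$$
It holds in the following cases.

* $R=\widehat S\mathfrak k$ (the *formal* case), by the radial homotopy.
* $R$ consists of the smooth or holomorphic functions on an open set star-shaped about $0$, for the same reason.
* $\mathfrak k$ is a compact Lie algebra, for instance abelian, and $R=C^\infty(U)$ with $U$ invariant and $H^1(U,\mathbb R)=H^3(U,\mathbb R)=0$. Here one averages over the adjoint group.

A *dynamical r-matrix* is an element $r\in(\wedge^2\mathfrak g\otimes R)^{\mathfrak k}$ with
$$\operatorname{CYB}(r)-\mathsf Dr=Z,\tag{1}$$
where
$$\operatorname{CYB}(r)=[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}],\qquad \mathsf Dr=\sum_i\big(h_i^1\partial^ir^{23}-h_i^2\partial^ir^{13}+h_i^3\partial^ir^{12}\big).$$

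Let $A$ be $R[[\hbar]]$ with the Poincaré–Birkhoff–Witt (PBW) star product $\star$, so that $\mu_x\star\mu_y-\mu_y\star\mu_x=\hbar\mu_{[x,y]}$. Give $\mathcal T_n=(U\mathfrak g^{\otimes n}\otimes R)[[\hbar]]$ the product induced by $\star$. The *shift* is
$$\delta:A\to\mathcal T_1,\qquad \delta(f)=\sum_n\frac{\hbar^n}{n!}\sum h_{i_1}\cdots h_{i_n}\otimes\partial^{i_1}\cdots\partial^{i_n}f.$$
It is an algebra homomorphism with $\delta(\mu_x)=\mu_x+\hbar x$.

An *associator for* $(\mathfrak g,Z)$ is an element $\Phi=1+\hbar^2\Phi_2+\cdots$ of $(U\mathfrak g^{\otimes3})^{\mathfrak g}[[\hbar]]$ such that $\operatorname{Alt}\Phi_2=Z$, $(1\otimes\varepsilon\otimes1)\Phi=1$, and
$$\Phi^{1,2,34}\Phi^{12,3,4}=\Phi^{2,3,4}\Phi^{1,23,4}\Phi^{1,2,3}.$$
Following [X2, EE1], a *twist quantization* of $r$ with associator $\Phi$ is a $\mathfrak k$-invariant element $J=1+\hbar J_1+\cdots$ of $\mathcal T_2$ such that $J_1-J_1^{2,1}=r$ and
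$$\Phi\,J^{12,3}\,(1\otimes1\otimes\delta)(J)=J^{1,23}J^{2,3}.\tag{2}$$

### 1.2. Known results

Let $\mathfrak g$ be a real quadratic Lie algebra with Casimir tensor $t$. Identify $\mathfrak g^*$ with $\mathfrak g$, and a skew operator $S$ with the bivector $(1\otimes S)t$. Let $c$ be an orthogonal automorphism fixing a quadratic subalgebra $\mathfrak k$ pointwise. Assume that $c\,e^{\operatorname{ad}\mu}-1$ is invertible on $\mathfrak p=\mathfrak k^\perp$ for generic $\mu\in\mathfrak k$.

Alekseev and Meinrenken [AM, Theorem 4.4] proved that
$$r_c(\mu)=\varphi(\operatorname{ad}\mu)\big|_{\mathfrak k}\ \oplus\ \frac12\,\frac{c\,e^{\operatorname{ad}\mu}+1}{c\,e^{\operatorname{ad}\mu}-1}\Big|_{\mathfrak p},\qquad \varphi(z)=\tfrac12\coth\tfrac z2-\tfrac1z,$$
solves (1) with $Z=\frac14[t^{12},t^{23}]$. These pairs $(\mathfrak g,\mathfrak k)$ are reductive.

Enriquez and Etingof [EE1, §4.4] conjectured that every formal dynamical r-matrix has a twist quantization. The best results known to me are the following.

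* **$Z=0$.** Calaque [C1] proved the conjecture for reductive pairs, and for abelian $\mathfrak k$ with a complementary subalgebra. Xu [X1] and Alekseev–Calaque [AC] treated symplectic r-matrices.
* **$\mathfrak k=\mathfrak g$.** The conjecture holds for every $Z$ [EE1].
* **$\mathfrak k=0$.** This is the quantization problem for quasitriangular [EK1] and coboundary [EH] Lie bialgebras.
* **Abelian $\mathfrak k$.** Etingof–Schedler–Schiffmann [ESS] quantized Schiffmann's r-matrices for semisimple $\mathfrak g$. Halbout [H] treated reductive pairs when $Z=\operatorname{CYB}(r_0)$ for a constant $r_0$, allowing $\mathfrak g$ to be deformed.
* **The family $r_c$.** Enriquez–Etingof [EE2] quantized $r_c$ when $c-1$ is invertible on $\mathfrak p$, and in further cases under a polarization hypothesis.

At the end of [C1], Calaque asks whether a twist exists for every quasitriangular dynamical r-matrix, at least in the reductive and abelian cases.

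### 1.3. New results

**Theorem 1.** *For every pair $(\mathfrak g,Z)$ there is an associator $\Phi$ with the following property. If $(\mathfrak g,\mathfrak k)$ is reductive and $R$ is a base ring satisfying* (P), *then every dynamical r-matrix over $R$ has a twist quantization $J$ with associator $\Phi$, and $(\varepsilon\otimes1)J=(1\otimes\varepsilon)J=1$.*

*If $Z=\frac14[t^{12},t^{23}]$ with $t\in(S^2\mathfrak g)^{\mathfrak g}$, possibly degenerate, one may take $\Phi=\Psi(\hbar t^{12},\hbar t^{23})$ for any Drinfeld associator $\Psi$.*

Thus the Enriquez–Etingof conjecture holds for all reductive pairs and all $Z$, with $\mathfrak g$ undeformed. In the second case of the theorem, [EE1, §§4.3–4.4] shows that $(J^{2,1})^{-1}e^{\hbar t/2}J$ solves the quantum dynamical Yang–Baxter equation. So every formal quasitriangular dynamical r-matrix $r+t/2$ of a reductive pair is the classical limit of a quantum dynamical R-matrix.

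The next result strengthens the theorem of [AM] under exactly its hypotheses. It needs no polarization, and $r_c$ may have a pole at $0$.

**Corollary 2.** *For every $r_c$ there is an invariant neighbourhood $U$ of $0\in\mathfrak k$ such that $r_c$ has a smooth twist quantization on the set of $\mu\in U$ where $c\,e^{\operatorname{ad}\mu}-1$ is invertible on $\mathfrak p$.*

Not every Poisson homogeneous space has an equivariant quantization, and Etingof and Kazhdan [EK2] ask which ones do. Particular classes are treated in [EK2, DO, EE2].

**Corollary 3.** *Let $G$ be a connected real Poisson–Lie group with bivector $r_0^L-r_0^R$, where $r_0\in\wedge^2\mathfrak g$. There is a quantization $U_\hbar\mathfrak g$ of its Lie bialgebra, equal to $U\mathfrak g[[\hbar]]$ as an algebra, with the following property. If $K\subset G$ is closed and connected and $(\mathfrak g,\mathfrak k)$ is reductive, then every Poisson homogeneous structure on $G/K$ has a $U_\hbar\mathfrak g$-equivariant star product.*

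I do not prove the conjecture for non-reductive pairs, nor its analogue on arbitrary domains where (P) fails.

### 1.4. Method and credits

The obstructions to solving (2) order by order are $\wedge^3\mathfrak g$-valued and have no evident reason to vanish. We build from $r$ a monoidal category with a distinguished object $P$, and seek a coassociative coproduct on $P$. The obstructions to this problem are closed invariant 3-forms on the base, so (P) removes them. The twist is then read off from the coproduct.

The subalgebra $F_2$ in §2 comes from the Dirac structure of Liu and Xu [LX]. Verma modules as coalgebras in Drinfeld's category come from [EK1]; see also [LS]. Our use of two of them is modelled on Ševera's left and right centers [S]. Lifting idempotents in such categories is an idea of Sakáloš and Ševera [SS], and §4 is an equivariant form of their construction. The induction in §5 follows Vey's argument for symplectic manifolds [V]. Section 6 combines fusion of intertwiners [EV] with quantum moment maps as in [X2, AC].

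## 2. The classical data

Let $\mathfrak d=\mathfrak g\oplus\mathfrak g^*$ be the double of the Lie quasi-bialgebra determined by $Z$. It contains $\mathfrak g$ as a subalgebra, and
$$[x,\xi]=-\xi\circ\operatorname{ad}x,\qquad[\xi,\eta]=-(\xi\otimes\eta\otimes1)Z\qquad(x\in\mathfrak g,\ \xi,\eta\in\mathfrak g^*).$$
For dual bases $x_a,\xi^a$ put $\sigma_0=\sum x_a\otimes\xi^a$. The tensor $\sigma_0$ is $\mathfrak g$-invariant, and $\tau=\sigma_0+\sigma_0^{21}$ is $\mathfrak d$-invariant.

Fix $\mathfrak k,\mathfrak m,R,r$ as in Theorem 1. Regard $\mathfrak k^*$ as the abelian Lie algebra spanned by the $\partial^i$. The direct sum $\mathfrak a=\mathfrak d\oplus\mathfrak k^*$ acts on $R$, with $\mathfrak d$ acting by zero. Let $L=R\otimes\mathfrak a$ be the resulting Lie–Rinehart algebra. An $L$-module is an $R$-module with an $\mathfrak a$-action satisfying the Leibniz rule. Tensor products of $R$-modules are taken over $R$.

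For $x\in\mathfrak k$ and $\xi\in\mathfrak g^*$ put $r\xi=(\xi\otimes1)r$, $\partial_\xi=\sum\xi(h_i)\partial^i$, and
$$\hat x=x+\sum_j\mu_{[x,h_j]}\partial^j,\qquad p(\xi)=\xi-\partial_\xi+r\xi .$$
The map $x\mapsto\hat x$ is a Lie algebra homomorphism. Define
$$F_0=R\,\hat{\mathfrak k},\qquad F_1=R\otimes(\mathfrak g\oplus\mathfrak k^*),\qquad F_2=F_0\oplus R\,p(\mathfrak g^*),$$
$$\sigma=\sum_i\partial^i\otimes\hat h_i+\sum_ax_a\otimes p(\xi^a).$$
Expanding gives
$$\sigma=\sigma_0+r+\sum_i(\partial^i\otimes h_i-h_i\otimes\partial^i)+\sum_{i,j}\mu_{[h_i,h_j]}\,\partial^i\otimes\partial^j.\tag{3}$$
Finally, put $\mathfrak f=\mathfrak k$ and $\mathfrak n=\mathfrak m\oplus\mathfrak g^*\oplus\mathfrak k^*\subset\mathfrak a$.

**Lemma 2.1.**

1. *$F_1$ and $F_2$ are subalgebras, with $F_1+F_2=L$ and $F_1\cap F_2=F_0$. Some $R$-basis of $L$ contains bases of $F_0,F_1,F_2$.*
2. *$\sigma\in F_1\otimes F_2$ and $\sigma+\sigma^{21}=\tau$.*
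3. *$F_0=R\otimes\hat{\mathfrak f}$ and $L=F_0\oplus(R\otimes\mathfrak n)$. For $x\in\mathfrak f$, the operator $\operatorname{ad}\hat x$ preserves $\mathfrak n$ and kills $\sigma$.*

*Proof.* For the basis take the $\hat h_i$, a basis of $\mathfrak m$, the $\partial^i$, and the $p(\xi^a)$. Part 2 follows from the definition and (3). We have $[\hat x,\partial_\xi]=\partial_{[x,\xi]}$, and invariance of $r$ gives $[\hat x,p(\xi)]=p([x,\xi])$. This proves part 3.

It remains to show that $[p(\xi),p(\eta)]\in F_2$. Put $\omega=[r\xi,\eta]+[\xi,r\eta]\in R\otimes\mathfrak g^*$. Then $[p(\xi),p(\eta)]=p(\omega)+\partial_\omega+y$, where
$$y=[\xi,\eta]+[r\xi,r\eta]-r\omega-(\partial_\xi r)\eta+(\partial_\eta r)\xi\ \in R\otimes\mathfrak g.$$
For $\zeta\in\mathfrak g^*$ we have $\operatorname{CYB}(r)(\xi,\eta,\zeta)=\zeta([r\xi,r\eta])+\text{cyclic}$. Hence, by (1),
$$\zeta(y)=(\operatorname{CYB}(r)-\mathsf Dr-Z)(\xi,\eta,\zeta)+\partial_\zeta r(\xi,\eta)=\partial_\zeta r(\xi,\eta).$$
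Invariance of $r$ gives $\omega(h_j)=-h_j\cdot\big(r(\xi,\eta)\big)=\sum_i\mu_{[h_i,h_j]}\partial^ir(\xi,\eta)$. Therefore
$$y+\partial_\omega=\sum_i\partial^ir(\xi,\eta)\,\hat h_i\in F_0.\qquad\square$$

We call these the *dynamical data*. The statements of Lemma 2.1 also hold for the *constant data*
$$R=\Bbbk,\quad L=F_2=\mathfrak d,\quad F_0=F_1=\mathfrak f=\mathfrak g,\quad \hat x=x,\quad\mathfrak n=\mathfrak g^*,\quad\sigma=\sigma_0 .$$
The next section applies to both.

## 3. A monoidal category

Let $Q=U(L)$ be the enveloping algebra, regarded as a left $L$-module. An element of $Q^{\otimes n}$ defines a $\Bbbk$-multilinear operator $V_1\times\dots\times V_n\to V_1\otimes\dots\otimes V_n$ on any $L$-modules. Writing $\sigma=\sum q\otimes p$ with $q\in F_1$ and $p\in F_2$, put
$$v\bullet w=v\otimes w+\tfrac\hbar2\,\sigma(v,w),\qquad\sigma(v,w)=\sum qv\otimes pw .$$

Fix a Drinfeld associator $\Psi(X,Y)=1+\frac1{24}[X,Y]+\cdots$. These exist over $\mathbb Q$ [D]. Let $\mathcal C$ be the category of $L$-modules with morphisms $\mathcal C(V,W)=\operatorname{Hom}_L(V,W)[[\hbar]]$.

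The tensor $\tau$ acts $L$-linearly on $V\otimes W$. By [D], $\mathcal C$ is braided monoidal with unit $R$. The braiding is $(12)\circ e^{\hbar\tau/2}$ and the associativity constraint is
$$\Psi(\hbar\tau^{12},\hbar\tau^{23}):(V_1\otimes V_2)\otimes V_3\to V_1\otimes(V_2\otimes V_3).$$
We bracket tensor products from the left and usually suppress these constraints. They are the ordinary ones modulo $\hbar^2$.

**Proposition 3.1.** *There are a monoidal category $\mathcal X$ and a strict monoidal functor $\mathcal C\to\mathcal X$, equal to the identity on objects, with the following properties. We write $\boxtimes$ for the tensor product of morphisms in $\mathcal X$.*

(a) *$\mathcal X(V,W)=\operatorname{Hom}_{F_0}(V,W)[[\hbar]]$, and the functor is the inclusion. Composition with a morphism of $\mathcal C$, on either side, is ordinary composition.*

(b) *Composition is ordinary modulo $\hbar^2$, and $\boxtimes$ is ordinary modulo $\hbar$.*

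(c) *$(f\boxtimes g)(v\bullet w)\equiv f(v)\bullet g(w)\pmod{\hbar^2}$.*

*Proof.* For $i=1,2$ let $M_i=Q/QF_i$. This is a cocommutative coalgebra in $L$-modules, with coproduct $\Delta_i(1)=1\otimes1$. Lemma 2.1(2) gives $\tau(1\otimes1)=0$, so $\tau\Delta_i=0$. Hence $\tau^{12}$ and $\tau^{23}$ kill the image of the iterated coproduct. It follows that $M_i$, with the same structure maps, is a cocommutative coalgebra in $\mathcal C$.

Consider the comonad $TV=M_1\otimes V\otimes M_2$. Let $\mathcal X$ be its co-Kleisli category:
$$\mathcal X(V,W)=\mathcal C(TV,W),\qquad g\circ_{\mathcal X}f=g\,(1\otimes f\otimes1)(\Delta_1\otimes1\otimes\Delta_2).$$
The counits give the functor $\mathcal C\to\mathcal X$. Define $\theta:T(V\otimes W)\to TV\otimes TW$ by applying $\Delta_1$ and $\Delta_2$, followed by the positive permutation braid
$$M_1\otimes M_1'\otimes V\otimes W\otimes M_2\otimes M_2'\longrightarrow M_1\otimes V\otimes M_2\otimes M_1'\otimes W\otimes M_2' .$$
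Primes mark the second copies. There are three crossings: $(M_1',V)$, $(M_1',M_2)$ and $(W,M_2)$.

Positive permutation braids make the iterated tensor products $\mathcal C^n\to\mathcal C$ into monoidal functors, compatibly with iteration. Since the $M_i$ are coalgebras, $\theta$ makes $T$ an oplax monoidal functor. Since they are cocommutative, each $\Delta_i$ is a coalgebra morphism. Thus $T\to T^2$ is a monoidal transformation, and so is $T\to\mathrm{id}$.

Put $f\boxtimes g=(f\otimes g)\theta$. Monoidality of these two transformations says that $\boxtimes$ preserves composition and identities. The oplax axioms for $\theta$ say that the constraints of $\mathcal C$ are natural for $\boxtimes$. So $\mathcal X$ is monoidal.

By Lemma 2.1(1) and the PBW theorem [R], the map $Q/QF_0\to M_1\otimes M_2$, $1\mapsto1\otimes1$, is an isomorphism. Indeed, its associated graded map is the isomorphism $S(L/F_0)\to S(L/F_1)\otimes S(L/F_2)$. Therefore restriction to $1\otimes V\otimes1$ gives
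$$\operatorname{Hom}_L(TV,W)=\operatorname{Hom}_L\big(Q/QF_0,\operatorname{Hom}_R(V,W)\big)=\operatorname{Hom}_{F_0}(V,W).$$
This identification is natural for $L$-linear maps, which proves (a). Composition involves no braiding, and the braiding is ordinary modulo $\hbar$, which proves (b).

For (c), let $\tilde f,\tilde g$ be the $L$-linear maps corresponding to $f,g$. For $q\in F_1$ and $p\in F_2$, their $L$-linearity gives
$$\tilde f(1\otimes v\otimes q1)=[q,f]v,\qquad\tilde g(p1\otimes w\otimes1)=[p,g]w .$$
At first order, the three crossings therefore contribute $\hbar/2$ times
$$\sum\big(fq\otimes[p,g]+[q,f]\otimes[p,g]+[q,f]\otimes gp\big)=\sum\big(qf\otimes pg-fq\otimes gp\big).$$
This is (c). $\square$

From now on $\mathcal X$ denotes the idempotent completion. Its morphism spaces are $\hbar$-adically complete and torsion-free. A $\Bbbk[[\hbar]]$-linear map between such modules is bijective if it is bijective modulo $\hbar$.

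A *right $\mathfrak f$-action* on an object is an antihomomorphism $u\mapsto\rho_u$ from $U\mathfrak f$ to its endomorphisms. Tensor products carry the diagonal action, and the unit carries the trivial action. On morphisms between such objects, $\mathfrak f$ acts by $x\cdot f=f\rho_x-\rho_xf$. On $Q$, let $\rho_x$ be right multiplication by $\hat x$, which is a morphism of $\mathcal C$.

**Proposition 3.2.** *There is an $\mathfrak f$-invariant idempotent $e\in\mathcal X(Q,Q)$ whose reduction modulo $\hbar$ has image $U(F_0)=R\otimes U\mathfrak f$. The object $P=(Q,e)$ has the following properties.*

(a) *For an $L$-module $V$, composition with $e$ is a bijection $V[[\hbar]]=\mathcal C(Q,V)\to\mathcal X(P,V)$. Modulo $\hbar^2$ its inverse is evaluation at $1$. Precomposition with $\rho_x$ corresponds to the action of $\hat x$ on $V$.*

(b) *There is an invariant morphism $m:P\to P\otimes P$ with $m(1)\equiv1\bullet1\pmod{\hbar^2}$.*

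*Proof.* By PBW, $Q=\bigoplus_jU(F_0)\cdot\operatorname{sym}(S^j\mathfrak n)$. Each summand is a left $F_0$-module. It is stable under $\rho_x$ because $[\hat x,\mathfrak n]\subset\mathfrak n$. So the projection $e_0$ onto the summand $j=0$ is an invariant element of $\mathcal X(Q,Q)$.

Put $a=2e_0-1$. In the algebra $\mathcal X(Q,Q)$ we have $a^2\equiv1\pmod{\hbar^2}$. Hence
$$e=\tfrac12\big(1+a(a^2)^{-1/2}\big)$$
is an invariant idempotent congruent to $e_0$ modulo $\hbar^2$.

Part (a) follows from Proposition 3.1 and the equality $\operatorname{Hom}_{F_0}(U(F_0),V)=V$.

For (b), let $m'\in\mathcal C(Q,Q\otimes Q)$ send $1$ to $1\bullet1$. It is invariant because $\sigma$ is. Put $m=(e\boxtimes e)m'e$, and apply Proposition 3.1(c) together with $e_0(1)=1$. $\square$

We will also lift morphisms. Suppose $V$ has a right $\mathfrak f$-action by $L$-linear maps and $e'\in\mathcal X(V,V)$ is an invariant idempotent. A morphism $P\to(V,e')$ modulo $\hbar$ is an $F_0$-linear map $f_0:Q\to V$, and $e'f_0e$ lifts it. This *standard lift* depends linearly and $\mathfrak f$-equivariantly on $f_0$.

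## 4. The associator

Let $\mathcal G$ be the category $\mathcal X$ of the constant data. It depends only on $\mathfrak g,Z,\Psi$. We choose an object $H$ with a right $\mathfrak g$-action, and invariant morphisms $\Delta:H\to H\otimes H$ and $\varepsilon_H:H\to\Bbbk$.

**General case.** Let $H=(U\mathfrak d,e)$ and $\Delta=m$ be given by Proposition 3.2. Put $\varepsilon_H=\varepsilon e$.

**Quasitriangular case.** If $Z=\frac14[t^{12},t^{23}]$, the map $x+\xi\mapsto x+\frac12(\xi\otimes1)t$ is a homomorphism $\mathfrak d\to\mathfrak g$. This follows from invariance of $t$, which gives $[t^{13},t^{23}]=-[t^{12},t^{23}]$. The map sends $\sigma_0$ to $t/2$ and $\tau$ to $t$. We may then take instead the $\mathfrak d$-module $H=U\mathfrak g$, with its usual coproduct, counit and right multiplication.

In both cases $\mathcal G(H,H^{\otimes n})$ is a right $U\mathfrak g^{\otimes n}[[\hbar]]$-module under $\gamma\cdot u=\rho_u\gamma$. Modulo $\hbar$ it is the regular module. So it is free of rank one on any element reducing to $1^{\otimes n}$.

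We may assume that
$$(\varepsilon_H\boxtimes1)\Delta=(1\boxtimes\varepsilon_H)\Delta=1.\tag{4}$$
In the quasitriangular case this already holds. In the general case the two composites are $\rho_a$ and $\rho_b$, where $a,b\in U\mathfrak g[[\hbar]]$ are central and $\varepsilon(a)=\varepsilon(b)$. Proposition 3.1(c) gives $a\equiv b\equiv1\pmod{\hbar^2}$. Replacing $\Delta$ by $\varepsilon(a)\,\Delta\cdot(b^{-1}\otimes a^{-1})$ achieves (4) without changing $\Delta$ modulo $\hbar^2$.

Define $\Phi\in U\mathfrak g^{\otimes3}[[\hbar]]$ by the following equation, in which the associativity constraint of $\mathcal G$ is understood:
$$(\Delta\boxtimes1)\Delta=\big((1\boxtimes\Delta)\Delta\big)\cdot\Phi.\tag{5}$$
Invariance of $\Delta$ and freeness show that $\Phi$ is $\mathfrak g$-invariant. Equation (4) gives the counit condition.

There are two ways to pass from the left-bracketed fourfold coproduct to the right-bracketed one using (5). They give the factors $\Phi^{1,2,34}\Phi^{12,3,4}$ and $\Phi^{2,3,4}\Phi^{1,23,4}\Phi^{1,2,3}$. By freeness these are equal.

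In the quasitriangular case, evaluating (5) at $1$ gives $\Phi=\Psi(\hbar t^{12},\hbar t^{23})$. In the general case $\Phi\equiv1\pmod{\hbar^2}$, because $(1\bullet1)\bullet1\equiv1\bullet(1\bullet1)\pmod{\hbar^2}$. We check that $\operatorname{Alt}\Phi_2=Z$ at the end of §6.

From now on $\mathcal X$, $Q$ and $P$ refer to the dynamical data. There $M_1=R\otimes(U\mathfrak d/U\mathfrak d\,\mathfrak g)$, and the counit $M_2\to R$ is a coalgebra morphism. So $V\mapsto R\otimes V$, $f\mapsto1\otimes f$, is a monoidal functor $\mathcal G\to\mathcal X$. We keep the names $H,\Delta,\varepsilon_H$ for the images. Equations (4) and (5) hold in $\mathcal X$.

## 5. A coproduct and a moment map

Put
$$\mathcal P^n=\mathcal X(P,P^{\otimes n}),\qquad \mathcal Q^n=\mathcal C(Q,Q^{\otimes n})=Q^{\otimes n}[[\hbar]]\qquad(n\ge0).$$
Both are nonsymmetric operads, with $c\circ_ic'=(1\boxtimes\cdots\boxtimes c'\boxtimes\cdots\boxtimes1)c$. Hence both are graded Lie algebras under the Gerstenhaber bracket, and $\mathfrak k$ acts by derivations. For $m\in\mathcal P^2$, $c\in\mathcal P^1$ and $f\in\mathcal P^0$ we have
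$$\tfrac12[m,m]=(m\boxtimes1-1\boxtimes m)m,$$
$$[m,c]=(c\boxtimes1+1\boxtimes c)m-mc,\qquad[m,f]=(f\boxtimes1-1\boxtimes f)m .$$

By Proposition 3.2(a), each $c\in\mathcal P^n$ equals $\bar ce$ for a unique $\bar c\in\mathcal Q^n$. Since $c=e^{\boxtimes n}c$, the map $c\mapsto\bar c$ preserves the operations $\circ_i$. Modulo $\hbar$ it is the inclusion
$$R\otimes U\mathfrak k^{\otimes n}=U(F_0)^{\otimes n}\ \subset\ Q^{\otimes n}=R\otimes U\mathfrak a^{\otimes n}.$$
In particular, $c$ is divisible by $\hbar^j$ if and only if $\bar c$ is. Modulo $\hbar^2$, the operations in $\mathcal Q$ are the usual insertions of polydifferential operators.

We use the Hochschild–Kostant–Rosenberg (HKR) theorem in the following standard form; see [C2, §1].

* Modulo $\hbar$, the operator $b=[1\otimes1,-]$ is, up to sign, the $R$-linear cobar differential.
* The map $\operatorname{Alt}$ identifies its cohomology with $\wedge F_0$ for $\mathcal P$, and with $\wedge L$ for $\mathcal Q$.
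* The induced bracket is the Schouten bracket, up to nonzero constants depending on the degrees.

The contraction of $\mathcal P/\hbar$ onto its cohomology can be chosen $\mathfrak k$-equivariant. Indeed, $U\mathfrak k\cong S\mathfrak k$ as coalgebras and $\mathfrak k$-modules, and the cobar complex of $S\mathfrak k$ is completely reducible under $GL(\mathfrak k)$.

Identify $\wedge F_0$ with $\Omega$ by $\hat h_i\mapsto h_i$. If $c\in\mathcal P^n$ is a cocycle modulo $\hbar$, write $\operatorname{cl}(c)\in\Omega^n$ for its class. Call $m\in\mathcal P^2$ *admissible* if it is invariant and $\bar m\equiv1\otimes1+\frac\hbar2\sigma\pmod{\hbar^2}$. Admissible elements exist by Proposition 3.2(b).

**Lemma 5.1.** *Let $m$ be admissible.*

(a) *If $c\in\mathcal P^n$ is a cocycle modulo $\hbar$, then so is $c'=\hbar^{-1}[m,c]$. Moreover $\operatorname{cl}(c')=\kappa_n\,d\operatorname{cl}(c)$ for a nonzero constant $\kappa_n$.*

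(b) *$\frac12[m,m]=\hbar^2o$, where $o$ is a cocycle modulo $\hbar$ and $\operatorname{cl}(o)=0$.*

*Proof.* Since $b\sigma=0$, the element $[m,m]$ is divisible by $\hbar^2$.

(a) We have $\hbar[m,c']=\frac12[[m,m],c]\equiv0\pmod{\hbar^2}$, so $c'$ is a cocycle modulo $\hbar$. If $\bar c=c_0+\hbar c_1+\cdots$, then $\bar c'\equiv bc_1+\frac12[\sigma,c_0]\pmod\hbar$. Thus $\operatorname{cl}(c')$ is a fixed nonzero multiple of the Schouten bracket $[\operatorname{Alt}\sigma,\operatorname{cl}(c)]$.

The derivation $[\operatorname{Alt}\sigma,-]$ kills every $\hat x$, by Lemma 2.1(3). By (3), it sends $f\in R$ to a fixed nonzero multiple of $\sum\partial^if\,\hat h_i$. So it restricts on $\wedge F_0$ to a nonzero multiple of $d$.

(b) The identity $[m,[m,m]]=0$ shows that $o$ is a cocycle modulo $\hbar$. Its class lies in $\wedge^3F_0$. The projection $L\to R\otimes\mathfrak g$ along $R\otimes(\mathfrak g^*\oplus\mathfrak k^*)$ is injective on $F_0$, with an $R$-linear left inverse there. So it suffices to show that the $\mathfrak g^{\otimes3}$-component of the class vanishes.

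Modulo $\hbar$ and coboundaries,
$$\bar o=\tfrac14(\sigma\circ_1\sigma-\sigma\circ_2\sigma)+\tfrac1{24}[\tau^{12},\tau^{23}].$$
Apply this operator to three copies of $1\in R\otimes U\mathfrak d$. This discards the terms that differentiate an argument by some $\partial^i$. With $s=\sigma_0+r$, formula (3) gives
$$\tfrac14\Big((s^{13}+s^{23})s^{12}-(s^{12}+s^{13})s^{23}+\sum_i\big(\partial^ir^{12}h_i^3+h_i^1\partial^ir^{23}\big)\Big)+\tfrac1{24}[\tau^{12},\tau^{23}].$$

Write $s=s_-+\tau/2$ with $s_-$ antisymmetric. Inside the large parentheses, the terms involving $\tau$ vanish under $\operatorname{Alt}$. Those ending in $\tau$ are symmetric under a transposition, and the remaining two cancel after a cyclic permutation. So $\operatorname{Alt}$ of the whole expression is
$$-\operatorname{CYB}(s_-)+\mathsf Dr+\tfrac14[\tau^{12},\tau^{23}]=-\operatorname{CYB}(s)+\mathsf Dr .$$
Since $[\mathfrak g,\mathfrak g^*]\subset\mathfrak g^*$, the $\mathfrak g^{\otimes3}$-component of $\operatorname{CYB}(s)$ is
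$$\operatorname{CYB}(r)+\sum x_a\otimes x_b\otimes[\xi^a,\xi^b]=\operatorname{CYB}(r)-Z .$$
Equation (1) now gives $\operatorname{cl}(o)=0$. $\square$

**Proposition 5.2.** *There are an admissible $m$ with $[m,m]=0$ and an equivariant linear map $\nu:\mathfrak k\to\mathcal P^0=R[[\hbar]]$ such that*
$$\nu_x\equiv\mu_x\pmod\hbar,\qquad[m,\nu_x]=\hbar\rho_x .$$

*Proof.* Throughout, cochains modulo $\hbar$ are lifted by the standard lift.

Suppose $m$ is admissible and $\frac12[m,m]=\hbar^no$ with $n\ge2$. We first arrange that $\operatorname{cl}(o)=0$. For $n=2$ this is Lemma 5.1(b).

Let $n\ge3$. Since $[m,o]=0$, Lemma 5.1(a) shows that the invariant 3-form $\operatorname{cl}(o)$ is closed. By (P) there is an invariant $\beta\in\mathcal P^2$, a cocycle modulo $\hbar$, with $\kappa_2\,d\operatorname{cl}(\beta)=-\operatorname{cl}(o)$. Replace $m$ by $m+\hbar^{n-1}\beta$. Since $2n-2>n$, this changes $o$ modulo $\hbar$ by $\hbar^{-1}[m,\beta]$. The new class is zero.

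Now $o\equiv-b\gamma\pmod\hbar$ for an invariant $\gamma\in\mathcal P^2$. Replacing $m$ by $m+\hbar^n\gamma$ makes $[m,m]$ divisible by $\hbar^{n+1}$. All these corrections preserve admissibility and tend to zero $\hbar$-adically. Their limit satisfies $[m,m]=0$.

To construct $\nu$, start with $\nu_x=\mu_x$. By (3),
$$\overline{[m,\mu_x]}\equiv\tfrac\hbar2\big(\sigma(\mu_x,-)-\sigma(-,\mu_x)\big)=\hbar\hat x=\hbar\bar\rho_x\pmod{\hbar^2}.$$
Suppose $\nu$ is equivariant and $\hbar\rho_x-[m,\nu_x]=\hbar^nc_x$ with $n\ge2$. Invariance of $m$ says that $[m,\rho_x]=0$. Hence $[m,c_x]=0$, and $x\mapsto\operatorname{cl}(c_x)$ is an equivariant family of closed 1-forms.

By (P), $\operatorname{cl}(c_x)=\kappa_0\,df_x$ for an equivariant linear map $f:\mathfrak k\to R$. Replacing $\nu_x$ by $\nu_x+\hbar^{n-1}f_x$ makes $\operatorname{cl}(c_x)$ zero. There are no nonzero coboundaries in $\mathcal P^1/\hbar$, so the new $c_x$ is divisible by $\hbar$. Passing to the limit gives $\nu$. $\square$

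## 6. Proof of Theorem 1

Fix $m$ and $\nu$ as in Proposition 5.2. Put $\Gamma(V)=\mathcal X(P,V)$, and define
$$v*w=(v\boxtimes w)m\in\Gamma(V\otimes W)\qquad(v\in\Gamma(V),\ w\in\Gamma(W)).$$
This product is associative and natural in $V,W\in\mathcal X$. For $L$-modules it is given by the bidifferential operator $\bar m$, under the identification of Proposition 3.2(a).

In particular, $\Gamma(R)=R[[\hbar]]$ is an associative algebra with a $\mathfrak k$-invariant bidifferential product, and each $\Gamma(V)$ is a bimodule over it. Proposition 5.2 gives
$$\nu_x*v-v*\nu_x=\hbar\,v\rho_x.\tag{6}$$
Taking $v=\nu_y$ gives $\nu_x*\nu_y-\nu_y*\nu_x=\hbar\nu_{[x,y]}$.

**Lemma 6.1.** *There is an invariant series of differential operators $1+O(\hbar)$ that is an algebra isomorphism $A\to\Gamma(R)$ and sends $\mu_x$ to $\nu_x$.*

*Proof.* After transporting $*$ by the invariant operator $1+\sum_i(\nu_{h_i}-\mu_{h_i})\partial^i$, we may assume $\nu=\mu$.

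Suppose $*$ and $\star$ agree modulo $\hbar^n$, with $n\ge1$. Their difference at order $\hbar^n$ is an invariant Hochschild 2-cocycle. Its antisymmetrization is a bivector vanishing on all pairs $(\mu_x,\mu_y)$, so it is zero. By equivariant HKR, now for the coalgebra $S\mathfrak k^*$, the cocycle equals $bS$ for an invariant differential operator $S$.

After subtracting the invariant vector field $\sum_iS(\mu_{h_i})\partial^i$, we may assume $S(\mu_x)=0$. Transport by $1\pm\hbar^nS$ then fixes the $\mu_x$ and makes the products agree modulo $\hbar^{n+1}$. Iterate. $\square$

Identify $A$ with $\Gamma(R)$ by this lemma. Its unit acts as the identity on either side of every $\Gamma(V)$, because it acts by an idempotent congruent to the identity modulo $\hbar$.

Make $\Gamma(H^{\otimes n})$ a right $\mathcal T_n$-module by
$$\gamma\cdot(u\otimes a)=(\rho_u\gamma)*a\qquad(u\in U\mathfrak g^{\otimes n},\ a\in A).$$
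This action is $\mathfrak k$-equivariant. Modulo $\hbar$ it is the regular module $U\mathfrak g^{\otimes n}\otimes R$. So $\Gamma(H^{\otimes n})$ is free of rank one on any element reducing to $1^{\otimes n}$.

**A generator.** Let $E$ be $U\mathfrak d$ in the general case and $U\mathfrak g$ in the quasitriangular case. Then $\Gamma(H)\subset(R\otimes E)[[\hbar]]$. Let $v\in\Gamma(H)$ be the standard lift of the inclusion $R\otimes U\mathfrak k\to R\otimes U\mathfrak g$. It is $\mathfrak k$-invariant, and $v\equiv1\pmod{\hbar^2}$.

Both $\varepsilon_Hv$ and the unit of $\Gamma(R)$ are congruent to $1\in R$ modulo $\hbar^2$; for the unit, use $\sigma(1,f)=0$. Replacing $v$ by $v*(\varepsilon_Hv)^{-1}$, we may therefore also assume that $\varepsilon_Hv$ is the unit.

We claim that
$$a*v=v\cdot\delta(a)\qquad(a\in A).\tag{7}$$
For $a=\mu_x$ this is (6), since $v\rho_x=\rho_xv$. The set of $a$ satisfying (7) is a subalgebra, so it contains the polynomials. Both sides of (7), viewed in $(R\otimes E)[[\hbar]]$, are series of differential operators in $a$. Hence (7) holds for all $a$.

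**The twist.** Define $J\in\mathcal T_2$ by
$$v*v=(\Delta v)\cdot J.\tag{8}$$
Then $J\equiv1\pmod\hbar$. It is $\mathfrak k$-invariant because $v*v$ and $\Delta v$ are. Applying $\varepsilon_H\boxtimes1$ and $1\boxtimes\varepsilon_H$ to (8), and using (4), gives the counit conditions.

By naturality of $*$ and invariance of $\Delta$,
$$(\Delta v)*v=(\Delta\boxtimes1)(v*v)=\big((\Delta\boxtimes1)\Delta v\big)\cdot J^{12,3}.$$
Similarly, $v*(\Delta v)=\big((1\boxtimes\Delta)\Delta v\big)\cdot J^{1,23}$. Put $w=(1\boxtimes\Delta)\Delta v$. Equations (8), (7) and (5) give
$$(v*v)*v=\big((\Delta v)*v\big)\cdot(1\otimes1\otimes\delta)(J)=w\cdot\Phi\,J^{12,3}\,(1\otimes1\otimes\delta)(J),$$
$$v*(v*v)=\big(v*(\Delta v)\big)\cdot J^{2,3}=w\cdot J^{1,23}J^{2,3}.$$
The left sides are equal, and $w$ freely generates $\Gamma(H^{\otimes3})$. This proves (2).

**The classical limit.** By (3), modulo $\hbar^2$ we have
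$$v*v\equiv1\otimes1+\tfrac\hbar2(\sigma_0+r)(1\otimes1).$$
In the general case $\Delta v\equiv1\otimes1+\frac\hbar2\sigma_0$, so $J_1=r/2$. In the quasitriangular case $\Delta v\equiv1\otimes1$, so $J_1=r/2+t/4$. In both cases $J_1-J_1^{2,1}=r$.

Finally, antisymmetrizing the coefficient of $\hbar^2$ in (2), as in the proof of Lemma 5.1(b), gives
$$\operatorname{Alt}\Phi_2=\operatorname{CYB}(r)-\mathsf Dr=Z.$$
At least one formal $r$ exists for every $(\mathfrak g,Z)$, by Lemma 7.1 below with $\mathfrak k=\mathfrak g$. So $\Phi$ is always an associator for $(\mathfrak g,Z)$. It was constructed independently of $\mathfrak k$, $R$ and $r$. $\square$

## 7. Proofs of the corollaries

### 7.1. Proof of Corollary 2

We use the quantum composition formula [AC, Proposition 0.3 and Theorem 0.4], which says the following. Let $\mathfrak h=\mathfrak l\oplus\mathfrak q$ be a reductive splitting. Suppose the form $\omega_\lambda(x,y)=\lambda([x,y]_{\mathfrak l})$ on $\mathfrak q$ is nondegenerate for some $\lambda\in\mathfrak l^*$. Suppose a dynamical r-matrix $r$ on an invariant open set $W\subset\mathfrak h^*$ has a smooth twist quantization. Then $r|_{\mathfrak l^*}-\omega^{-1}$ has one with the same associator, on the part of $W\cap\mathfrak l^*$ where $\omega$ is nondegenerate.

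If $\omega(x,y)=B(Sx,y)$ for a nondegenerate symmetric form $B$, then $-\omega^{-1}$ corresponds to the operator $S^{-1}$ in the convention of §1.2.

Let $B$ be the form on $\mathfrak g$. Write the Jordan decomposition as $c=c_0e^N$, with $c_0$ semisimple and $N$ a nilpotent skew derivation. Then $c_0$ fixes $\mathfrak k$ and $N$ kills $\mathfrak k$. Put $\mathfrak h=\mathfrak g^{c_0}$ and $\mathfrak q=\mathfrak h\cap\mathfrak p$.

Form the quadratic double extension $\mathfrak g'=\mathbb RN\oplus\mathfrak g\oplus\mathbb Rz$. Here $z$ is central, the isotropic vectors $N,z$ are orthogonal to $\mathfrak g$, and
$$[x,y]'=[x,y]+B(Nx,y)z,\qquad[N,x]'=Nx,\qquad B(N,z)=1 .$$
Extend $c_0$ by the identity on $N$ and $z$. Let $r'$ be the Alekseev–Meinrenken r-matrix of $(\mathfrak g',c_0)$ over the full fixed subalgebra $\mathbb RN\oplus\mathfrak h\oplus\mathbb Rz$.

Write a tilde for the sum with $\mathbb Rz$. Since $z$ is central and $\varphi(0)=0$, the function $r'$ is constant along $z$ and takes values in $\wedge^2\tilde{\mathfrak g}$. Its right-hand side $Z'$ lies in $\wedge^3\tilde{\mathfrak g}$ and reduces to $Z$ modulo $z$. Thus $r'$ is a dynamical r-matrix for the reductive pair $(\tilde{\mathfrak g},\tilde{\mathfrak h})$. Its argument is $(\mu,s)\in\mathfrak h\times\mathbb R=\tilde{\mathfrak h}^*$, corresponding to $\mu+sN$.

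Let $W$ be the set where all eigenvalues of $\operatorname{ad}\mu+sN$ have modulus less than $\epsilon$. It is open, invariant and star-shaped. For small $\epsilon$, the function $r'$ is smooth on $W$. Theorem 1 gives a twist quantization there.

Apply the composition formula to $\tilde{\mathfrak h}=\tilde{\mathfrak k}\oplus\mathfrak q$. Here $S=(\operatorname{ad}\mu+sN)|_{\mathfrak q}$ and $\varphi(S)+S^{-1}=\frac12\coth(S/2)$. So the resulting r-matrix is $(\mu,s)\mapsto r_{c_0e^{sN}}(\mu)$. At $s=1$, the operator $S$ is invertible whenever $c\,e^{\operatorname{ad}\mu}-1$ is invertible on $\mathfrak p$.

Since $N$ is nilpotent, $U=\{\mu\in\mathfrak k:(\mu,1)\in W\}$ is an invariant neighbourhood of $0$. The PBW product for the direct sum $\tilde{\mathfrak k}=\mathfrak k\oplus\mathbb Rz$ contains no $s$-derivatives. Applying $U\tilde{\mathfrak g}\to U\mathfrak g$, $z\mapsto0$, also removes the $s$-derivatives from the shift. We may therefore set $s=1$ in the twist equation, and this gives a twist quantization of $r_c$. $\square$

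### 7.2. Proof of Corollary 3

The following lemma is a variant of results in [ES, C1]. It does not use Theorem 1.

**Lemma 7.1.** *Let $(\mathfrak g,\mathfrak k)$ be reductive and let $\varpi\in(\wedge^2\mathfrak m)^{\mathfrak k}$. If $\operatorname{CYB}(\varpi)-Z$ vanishes in $\wedge^3(\mathfrak g/\mathfrak k)$, then there is a formal dynamical r-matrix with $r(0)=\varpi$.*

*Proof.* The operator $\mathsf D=\sum h_i\wedge\partial^i$ and the Schouten bracket make $(\wedge\mathfrak g\otimes\widehat S\mathfrak k)^{\mathfrak k}$ a differential graded Lie algebra [C1, §1.1]. The element $Z$ is closed and central. Hence, for any invariant $r$, the error $Y=\operatorname{CYB}(r)-\mathsf Dr-Z$ satisfies $\mathsf DY=[r,Y]$.

As a complex, this algebra is $(\Omega\otimes\wedge\mathfrak m)^{\mathfrak k}$. By the radial homotopy its cohomology is $(\wedge\mathfrak m)^{\mathfrak k}$, in polynomial degree zero.

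Start with $r=\varpi$. If the lowest term $Y_n$ of $Y$ has polynomial degree $n$, then $\mathsf DY_n=0$. So $Y_n=\mathsf Dr_{n+1}$ for an invariant $r_{n+1}$ of degree $n+1$. For $n=0$ this uses the hypothesis. Adding $r_{n+1}$ to $r$ raises the order of $Y$. Iterate. $\square$

Put $Z=\operatorname{CYB}(r_0)$, which is invariant. Let $\pi$ be a Poisson homogeneous structure on $G/K$. Then $\pi+r_0^R$ is $G$-invariant. So $\pi$ is the projection of $\varpi^L-r_0^R$ for some $\varpi\in(\wedge^2\mathfrak m)^{\mathfrak k}$. The Jacobi identity for $\pi$ says that $\operatorname{CYB}(\varpi)-Z$ vanishes in $\wedge^3(\mathfrak g/\mathfrak k)$.

Choose $r$ by Lemma 7.1. Theorem 1 gives twists $J$ for $r$ and $J_0$ for $r_0$ (with base $0$), having the same associator $\Phi$. Let $U_\hbar\mathfrak g$ be $U\mathfrak g[[\hbar]]$ with coproduct $J_0^{-1}\Delta_0(\cdot)J_0$, where $\Delta_0$ is the usual coproduct. By (2) and invariance of $\Phi$, this is a Hopf algebra quantizing the Lie bialgebra defined by $r_0$.

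Let $U\mathfrak g$ act by differentiation on either side of the argument of a function on $G$. For right $K$-invariant functions put
$$(f*f')(g)=(f\otimes f')\big(J_0^{-1}\,(g\otimes g)\,J(0)\big).$$
The result is right $K$-invariant, because $J(0)$ is $\mathfrak k$-invariant and $K$ is connected.

The two triple products of $f,f',f''$ are the values of $f\otimes f'\otimes f''$ on
$$(J_0^{12,3}J_0^{1,2})^{-1}\,g^{\otimes3}\,J^{12,3}(0)J^{1,2}(0)\qquad\text{and}\qquad(J_0^{1,23}J_0^{2,3})^{-1}\,g^{\otimes3}\,J^{1,23}(0)J^{2,3}(0).$$
Evaluation at $0$ is a character of $A$, so we may evaluate (2) at $0$. The shift then contributes only terms whose third factor ends in $\mathfrak k$, and these kill $f''$. Since $\Phi$ commutes with $g^{\otimes3}$, equation (2) for $J$ and $J_0$ shows that the two triple products agree.

The counit conditions make $1$ a unit. The first-order commutator is given by $\varpi^L-r_0^R$, that is, by $\pi$. Finally, for $u\in U\mathfrak g$,
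$$(f*f')(ug)=(f\otimes f')\big(J_0^{-1}\Delta_0(u)J_0\cdot J_0^{-1}(g\otimes g)J(0)\big).$$
So $(C^\infty(G/K)[[\hbar]],*)$ is a right $U_\hbar\mathfrak g$-module algebra. $\square$
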